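# On nonuniqueness for Calderón's inverse problem below $W^{1,2}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge3$ we construct distinct isotropic conductivities with the same Dirichlet-to-Neumann map. They are bounded above and below and belong to $W^{1,p}$ for all $p<2$. By a recent uniqueness theorem for $W^{1,2}$, this range is optimal.

## 1. Introduction

An isotropic conductivity on a bounded Lipschitz domain $\Omega\subset\mathbb R^n$ is a positive measurable function $\gamma$. We call it *uniformly elliptic* if $\gamma$ and $1/\gamma$ are bounded. A voltage $f\in H^{1/2}(\partial\Omega)$ then produces a unique potential $u\in H^1(\Omega)$ with
$$L_\gamma u:=\nabla\cdot\gamma\nabla u=0\ \text{ in }\Omega,\qquad u|_{\partial\Omega}=f, \tag{1}$$
and the Dirichlet-to-Neumann map is $\Lambda_\gamma f=\gamma\partial_\nu u|_{\partial\Omega}$. Its quadratic form is
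$$Q_\gamma(f)=\inf\Big\{\int_\Omega\gamma|\nabla u|^2dx:\ u\in W^{1,1}(\Omega),\ u|_{\partial\Omega}=f\Big\},$$
which also makes sense without uniform ellipticity.

Calderón [C] asked whether these measurements determine $\gamma$. For anisotropic conductivities one can at most hope for uniqueness up to a change of variables. Greenleaf, Lassas and Uhlmann [GLU] showed that even this fails if the conductivity may degenerate on a surface. We will show that nonuniqueness persists for isotropic, uniformly elliptic conductivities having a full derivative in $L^p$, for every $p<2$.

In the plane, uniform ellipticity suffices for uniqueness [AP]. For $n\ge3$, uniqueness was proved for smooth conductivities in [SU], for Lipschitz ones in [CR], and for uniformly elliptic $W^{1,n}$ conductivities in [H], [CJLT1]. Results for Hölder conductivities are in [L], [CJLT2]. For one derivative, the best results are in a recent preprint of Chen, Jiang, Liu and Tao [CJLT2, Theorems 1.1 and 1.4].

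**Theorem 1.** *Let $n\ge3$ and $Q_{\gamma_1}=Q_{\gamma_2}$. Then $\gamma_1=\gamma_2$ if either*

(a) *$\gamma_1,\gamma_2$ are uniformly elliptic and belong to $W^{1,2}(\Omega)$, or*

(b) *$\log\gamma_1,\log\gamma_2\in W^{1,n}(\Omega)$.*

They conjecture that (b) fails for each exponent $p<n$. In the other direction, a preprint of OpenAI [O] gives a uniformly elliptic isotropic counterexample in $L^\infty$ for $n=3$. This was improved in [CJLT2, Theorem 1.2].

**Theorem 2.** *Let $n\ge3$, $0<s<1$, $p\ge1$ and $sp<1/2$. On a ball there are distinct uniformly elliptic $\gamma_1,\gamma_2\in W^{s,p}$ with $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$.*

Theorem 3 below replaces $sp<1/2$ by $sp<2$ and removes the restriction $s<1$. Theorem 4 proves the conjecture on (b) for $p<n-1$. Neither proof uses Theorem 1 or 2.

Our overall plan comes from [O]. One forces all solutions to be constant on a Cantor set, and then multiplies the conductivity by the square of a potential whose source lies on that set. A conformal factor was used earlier, for partial data, in [DKN].

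The plan requires a failure of unique continuation, and the difficulty is to obtain this with a Sobolev coefficient. As in the examples of Pliś [P] and Miller [M], our solution passes through waves of increasing frequency. The new point is that the conductivity has to oscillate appreciably only in thin tubes around line segments.

## 2. Counterexamples

From now on $n\ge3$, and all conductivities are isotropic. Our main result is the following.

**Theorem 3.** *Let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz domain and $B\subset\subset\Omega$ a ball. There are a Cantor set $K\subset B$ of Hausdorff dimension $n-2$, a conductivity $\gamma$, and an infinite-dimensional space $\mathcal W\subset L^\infty(\Omega)$ such that the conductivities*
$$\gamma_w=(1+w)^2\gamma,\qquad w\in\mathcal W,\quad\|w\|_\infty\le\tfrac12,$$
*have the following properties.*

(i) *$C^{-1}\le\gamma_w\le C$ with $C=C(n)$. Moreover, $\gamma_w$ is continuous off $K$ and equals $1$ outside $B$.*

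(ii) *$\gamma_w\in W^{s,p}(\Omega)$ whenever $s>0$, $1\le p<\infty$ and $sp<2$.*

(iii) *$\Lambda_{\gamma_w}=\Lambda_\gamma$.*

Unlike in [GLU], the common boundary map is not asserted to be that of a homogeneous medium.

We will use the Gagliardo–Nirenberg embedding [BM], valid on $\mathbb R^n$ and on $\Omega$:
$$W^{s,p}\cap L^\infty\subset W^{\theta s,p/\theta},\qquad s>1,\quad 1\le p<\infty,\quad 0<\theta<1. \tag{2}$$
Together with Theorems 1(a) and 3, it settles the problem for all $s\ge1$.

**Corollary.** *Let $s\ge1$ and $1\le p<\infty$. The map $\gamma\mapsto\Lambda_\gamma$ is injective on the uniformly elliptic conductivities in $W^{s,p}(\Omega)$ if and only if $sp\ge2$.*

We begin the proof of Theorem 3 with a way of turning approximate solutions into exact ones. It uses oscillations in the manner of Nash [N], and the fact that fine isotropic mixtures behave anisotropically [MS].

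Recall that a test function with integral zero in a connected open set is the divergence of a smooth field compactly supported in that set. In a shell around a closed connected hypersurface, the field is found by integrating along the normals and solving a Laplace equation on the hypersurface. It then depends continuously on the function, with $C^k$ bounds polynomial in the inverse width of the shell.

Write $B_r=B(0,r)$. A family of pairs $(\gamma,u)$ of real smooth functions on $B_3$, with $\gamma>0$, is *admissible* if $\gamma$, $1/\gamma$ and $\nabla u$ are bounded in every $C^k(B_3)$ and, for some fixed $d$ and $c>0$,
$$\sum_{1\le|\alpha|\le d}|\partial^\alpha u|\ge c\quad\text{in }B_3. \tag{3}$$
No equation is assumed for $u$.

**Lemma 1.** *For an admissible family there are $\varepsilon_0>0$ and constants $C_k$ with the following property. If $F\in C_c^\infty(B_1;\mathbb R^n)$ and $\|F\|_\infty\le\varepsilon\le\varepsilon_0$, then there are smooth $a,v$, supported in $\overline B_2$, with*
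$$L_{\gamma+a}(u+v)=L_\gamma u+\nabla\cdot F, \tag{4}$$
$$\|a\|_{C^k}\le C_k\varepsilon^{1/4},\qquad \|v\|_{C^k}\le C_k(\varepsilon^{1/4}+\|F\|_{C^k}),\qquad k\ge1.$$

**Proof.** Let $R_j=2-1/j$, $A_j=\{R_j<|x|<R_{j+1}\}$ and $\varepsilon_j=2^{-j}C_0\varepsilon$ for $j\ge1$. We choose $a_j\in C_c^\infty(A_j)$, with $|a_j|\le\varepsilon_j^{1/4}$, by induction. Put $\gamma_j=\gamma+\sum_{i<j}a_i$, and let $v_j\in H_0^1(B_3)$ solve
$$L_{\gamma_j}(u+v_j)=L_\gamma u+\nabla\cdot F.$$
The induction hypothesis is
$$\|\nabla v_j\|_{L^2(B_3\setminus B_{R_j})}\le\varepsilon_j. \tag{5}$$
It holds for $j=1$ if $C_0$ is large. Assume it for $j$, and write $\delta=\varepsilon_j$. We may suppose $j\le\log_2(1/\delta)$.

*Step 1: moving the error into $A_j$.* Let $\chi$ be a radial cutoff which passes from $1$ to $0$ in the middle third of $A_j$. The function $L_{\gamma_j}(u+\chi v_j)-L_\gamma u-\nabla\cdot F$ is supported in that third and has integral zero. Since $L_\gamma v_j=0$ for $|x|>R_j$, interior estimates give
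$$L_{\gamma_j}(u+\chi v_j)=L_\gamma u+\nabla\cdot F+\nabla\cdot(\gamma G),\qquad \|G\|_{C^k}\le C_kj^{C_k}\delta,$$
with $G$ supported in the middle half of $A_j$.

For small $\eta>0$ put
$$P=\frac{\nabla u}{|\nabla u|^2+\eta^2},\qquad S=(G\cdot P)I-G\otimes P-P\otimes G.$$
Then $S\nabla u+G=\eta^2G/(|\nabla u|^2+\eta^2)$. By (3), on each ball of a fixed small radius some component of $\nabla u$ has a directional derivative of order less than $d$ bounded away from zero. The one-dimensional sublevel estimate therefore gives $|B_2\cap\{|\nabla u|<r\}|\le Cr^{1/d}$. Taking $r=\eta^{1/2}$, we obtain
$$\|S\nabla u+G\|_{L^2}\le Cj^C\delta\,\eta^{1/(4d)}. \tag{6}$$

*Step 2: imitating $S$ by a scalar.* Let $\xi_i$ run through the vectors $e_k$ and $(e_k\pm e_l)/\sqrt2$, $k<l$. The matrices $\xi_i\otimes\xi_i$ span the symmetric matrices and sum to $nI$. Write $S=\sum s_i\,\xi_i\otimes\xi_i$, with $s_i$ linear in $S$.

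Take $\psi\in C_c^\infty(A_j)$ equal to $1$ on the middle half of $A_j$. Set $\kappa=\delta\eta^{-2}$ and $b_i=\psi(\kappa-s_i)^{1/2}$, so that
$$n\kappa\psi^2I-\sum b_i^2\,\xi_i\otimes\xi_i=S. \tag{7}$$
Fix an integer $l\ge100$, and let $\lambda=\delta^{-1/l}$ and $\eta=\delta^{\theta}$. For small $\delta$ we have $|s_i|\le\kappa/2$ and $\|b_i\|_{C^k}\le C_k\delta^{1/2}(j/\eta)^{C_k}$. Hence, if $\theta=\theta(l)>0$ and then $\delta$ are small enough,
$$\|b_i\|_{C^{2l+3}}\le\delta^{1/2}\lambda^{1/10},\qquad\|\kappa\psi^2\|_{C^{2l+3}}\le\delta\lambda^{1/5}.$$
Define
$$q=\sqrt2\sum b_i\cos(\lambda\xi_i\cdot x),\qquad a_j=\gamma(q+n\kappa\psi^2).$$

We use the following correctors. For $V\in C_c^\infty(A_j;\mathbb C^n)$ and a fixed $\omega\in\mathbb R^n\setminus\{0\}$, there is $z\in C_c^\infty(A_j)$ with
$$\nabla\cdot\gamma(\nabla z+Ve^{i\lambda\omega\cdot x})=O(\lambda^{-2l}),\qquad \nabla z=-\frac{(V\cdot\omega)\omega}{|\omega|^2}e^{i\lambda\omega\cdot x}+O(\lambda^{-1}).$$
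The implied constants are at most $C_l\|V\|_{C^{2l+3}}$. Indeed, insert $z=e^{i\lambda\omega\cdot x}\sum_{k=1}^{2l+1}\lambda^{-k}z_k$ and compare powers of $\lambda$. Each $z_k$ is found by dividing by $\gamma|\omega|^2$.

Let $z'$ be the real corrector of $q\nabla u$. Up to $O(\delta\lambda^{-4/5})$, the field $q\nabla z'$ equals $-\sum b_i^2(\xi_i\cdot\nabla u)\xi_i$ plus oscillating terms. These have amplitudes $O(\delta\lambda^{1/5})$ and nonzero frequencies of the form $\lambda(\pm\xi_i\pm\xi_{i'})$. Let $z''$ be their real corrector, and put $z=z'+z''$.

The remaining terms $q\nabla z''$, $\kappa\psi^2\nabla z$ and $a_j\nabla(\chi v_j)$ are $O(\delta^{3/2}\lambda)$. Thus (6) and (7) give
$$\|L_{\gamma_{j+1}}(u+\chi v_j+z)-L_\gamma u-\nabla\cdot F\|_{H^{-1}}\le C_l\,\delta\,(j^C\eta^{1/(4d)}+\lambda^{-1/2}).$$
The function $\chi v_j+z$ vanishes outside $B_{R_{j+1}}$. The energy estimate therefore gives (5) for $j+1$, provided that $\delta$ is below a threshold $\delta_l$. Decreasing $\delta_l$, we also have $\|a_j\|_{C^k}\le\delta^{1/4}$ for $k\le l/5$.

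*Step 3: convergence.* Arrange that $\delta_l\downarrow0$ and $C_0\varepsilon_0\le\delta_{100}$. At each step use the largest $l$ with $\varepsilon_j\le\delta_l$. For fixed $k$, the steps with $l<5k$ have $\varepsilon_j$ bounded below. Hence $\|a_j\|_{C^k}\le C_k\varepsilon_j^{1/4}$ for all $j$ and $k$, and $a=\sum a_j$ has the required bounds.

The $v_j$ converge in $H^1_0$ to a solution $v$ of (4), which vanishes outside $B_2$ by (5). Schauder estimates for $L_{\gamma+a}v=\nabla\cdot(F-a\nabla u)$ finish the proof. $\square$

**Remark.** Lemma 1 can be used on a locally finite family of balls $B(x_i,r_i)$, with weights $m_i>0$. Suppose that:

- each tripled ball meets at most $J$ others, and these have comparable radii and weights;
- the pairs $(\gamma(x_i+r_i\,\cdot),\,u(x_i+r_i\,\cdot)/m_i)$ form an admissible family;
- $F=\sum F_i$, where $F_i\in C_c^\infty(B(x_i,r_i))$ and $\|r_im_i^{-1}F_i(x_i+r_i\,\cdot)\|_{C^k}\le C_k\varepsilon_i$.

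Divide the tripled balls into $J+1$ classes of disjoint balls, and treat one class after another. If $\sup\varepsilon_i$ is small, the pairs remain admissible at each of these finitely many stages. We obtain (4) with $a=\sum a_i$ and $v=\sum v_i$, where the rescaled $a_i$ and $v_i/m_i$ are supported in $\overline B_2$ and are $O(\varepsilon_i^{1/4})$ in every $C^k$.

Let now $O$ be a bounded smooth convex domain, and let $t$ be the signed distance to $\partial O$, negative in $O$. A *collar* is a set $\{t'<t<t''\}$ in a small tubular neighborhood of $\partial O$. We say that $u$ has *finite type* if $\nabla u$ vanishes to infinite order at no point.

**Lemma 2.** *Let $\gamma>0$ and $u_*$ be smooth on the closure of a collar $A$, where $u_*$ has finite type and $L_\gamma u_*=0$. Let $u$ be another solution with the same total flux through $A$, taken from a fixed bounded subset of $C^\infty(\overline A)$. If $u$ is close enough to $u_*$, there are smooth $\gamma',u'$ with $L_{\gamma'}u'=0$ which equal $\gamma,u$ near one prescribed end of $A$ and $\gamma,u_*$ near the other. Moreover, $\gamma'\ge\gamma/2$, and $\gamma'$ stays in a bounded subset of $C^\infty$.*

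**Proof.** Join $u$ to $u_*$ by a cutoff. The error has integral zero, so it equals $\nabla\cdot F$ with $F$ supported in a fixed compact subset of $A$. The field $F$ is small and bounded in $C^\infty$, whence $\|F\|_{C^k}\le C_k\|F\|_\infty^{1/2}$. Apply the Remark to $-F$ with finitely many balls. $\square$

The next result is the main step. It shows that unique continuation fails for a continuous conductivity which, by (2), lies in $W^{1,p}$ for every $p<n-1$.

**Proposition 1.** *For some $\delta>0$ there are functions $\gamma^\sharp,u^\sharp$ on $\{t>-\delta\}$ with $L_{\gamma^\sharp}u^\sharp=0$ such that:*

(a) *$\gamma^\sharp$ is continuous, smooth off $\partial O$, equal to $1$ outside $O$, and $\frac12\le\gamma^\sharp\le2$;*

(b) *$u^\sharp$ is smooth, vanishes outside $O$, and has finite type in $\{-\delta<t<0\}$;*

(c) *$\gamma^\sharp-1\in W^{s,1}$ for all $0<s<n-1$.*

**Proof.** We build an almost harmonic function from waves $V$ with cutoffs $0\le\chi\le1$, arranged in generations $j\ge j_0$. Here $j_0$ is large, and $o(1)$ refers to $j\to\infty$. Put
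$$\sigma=-1/t,\quad t_j=-1/j,\quad N_j=j^2e^j,\quad \ell_j=j^{-4},\quad b_j=e^{-j},\quad R_j=b_j/j,$$
$$g_j(z)=-e^{-1/z}\Big(1+\frac{(j+1/z)^2}{j}\Big).$$
Thus $N_jb_j=j^2$ and $g_j(t)=-e^\sigma(1+(\sigma-j)^2/j)$. In the complex disc $|z-t_j|\le4j^{-2}$ we have $|g_j^{(k)}|\le C_kN_jj^{2k-2}$. On its real diameter, $-g_j'$ is comparable to $N_j$.

Let $\Gamma_j$ be a maximal $\ell_j$-separated subset of $\partial O$. For $y\in\Gamma_j$ let $\tau=(x-y)\cdot\nu(y)$, and let $\rho$ be the distance to the normal line through $y$. Consider the cylinder and its core,
$$Z=\{|\tau-t_j|\le3j^{-2},\ \rho\le4\ell_j\},\qquad Z^0=\{|\tau-t_j|\le2j^{-2},\ \rho\le12b_j\}.$$
Near $Z$ we have $t=\tau+O(\rho^2)$, $\nabla t=\nu(y)+O(\rho)$ and $\rho=(1+o(1))|\pi(x)-y|$, where $\pi$ is the projection onto $\partial O$.

Each cylinder meets a bounded number of others, all from generations $j+O(1)$. We can therefore assign numbers $\beta\in[N_j,2N_j]$ to the cylinders, one at a time, so that $|\beta-\beta'|\ge cN_j$ for intersecting cylinders.

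*Step 1: outer waves.* Let $\Phi(z)=g_j(z)+i\beta z$, $q=(n-2)/2$ and $M=4n$. Define
$$V=\sum_{k=0}^Mc_k\,\rho^{-q-k}\,(e^\Phi)^{(M-k)}(\tau+i\rho),$$
where $c_0=1$ and $2i(k+1)c_{k+1}=\big(k(k+1)-q(q-1)\big)c_k$. For a holomorphic function $h$ of $\tau+i\rho$,
$$\Delta(\rho^{-q-k}h)=-2ik\rho^{-q-k-1}h'+\big(k(k+1)-q(q-1)\big)\rho^{-q-k-2}h.$$
The sum telescopes, and
$$\Delta V=\mathrm{const}\cdot\rho^{-q-M-2}e^\Phi. \tag{8}$$

For $b_j/2\le\rho\le5\ell_j$ we have $N_j\rho\ge j^2/2$ and $V=(1+o(1))\rho^{-q}(\Phi')^Me^\Phi$. The factor in front of $e^\Phi$ has modulus $e^{O(j)}$. Expanding $g_j$ at $t$, we get
$$\log|V|=g_j(t)-(1+o(1))\beta\rho. \tag{9}$$
The cutoff $\chi$ for this wave is supported in $Z\cap\{\rho\ge b_j\}$. It equals $1$ where $|\tau-t_j|\le2j^{-2}$ and $2b_j\le\rho\le3\ell_j$, and $|\partial^\alpha\chi|\le C_\alpha b_j^{-|\alpha|}$.

*Step 2: core waves.* Put
$$\phi=g_j(t)-\frac{N_j\rho^2}{4b_j},$$
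and take a maximal $R_j$-separated subset of $Z^0$. To each of its points $x_*$ attach a wave
$$V=e^{\phi+i\xi\cdot x},\qquad \xi\perp\nabla\phi(x_*),\quad|\xi|=|\nabla\phi(x_*)|.$$
Its cutoff equals $1$ on $B(x_*,R_j)$, is supported in $B(x_*,2R_j)$, and has derivatives $O(R_j^{-|\alpha|})$.

Near $Z^0$, both $|\nabla\phi|$ and $-\partial_\tau\phi$ are comparable to $N_j$, while $\partial^\alpha\phi=O(N_j^{|\alpha|}j^{-2})$ for $|\alpha|\ge2$. Since $R_j=j/N_j$, it follows that
$$|\partial^\alpha\Delta(\chi V)|\le C_\alpha j^{-1}N_j^{2+|\alpha|}|V|. \tag{10}$$

For a wave of either kind let $\zeta=\nabla V/V$. Then $|\zeta|$ and $|\nu(y)\cdot\zeta|$ are comparable to $N_j$, and $\partial^\alpha\zeta=o(N_j^{1+|\alpha|})$ for $\alpha\ne0$. We choose the vectors $\xi$ so that the following holds.

(S) *At each point, the vectors $\pm\operatorname{Im}\zeta$ of the waves whose supports contain the point are separated from one another by at least $cN_j$.*

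For outer waves (S) follows from $\operatorname{Im}\zeta\cdot\nabla t=\beta+o(N_j)$. Each $\xi$ ranges over a sphere of dimension $n-2\ge1$ and radius comparable to $N_j$. When its turn comes, it has to avoid only a bounded number of balls of radius $2cN_j$. This is possible for small $c$.

*Step 3: the outer waves are cut off where they are negligible.* Let $m(x)=\max\chi(x)|V(x)|$, the maximum over all waves. We claim that, for large $j$ and within distance $R_j$ of $\operatorname{supp}\chi$,
$$|V|\le m,\quad\text{and for an outer wave}\quad |V|\le e^{-j^2/4}m\ \text{ wherever }\chi\ne1. \tag{11}$$

All waves of generation $j$ satisfy $|V|\le e^{g_j(t)}$. If $|\sigma-j|\le1$, some axis of generation $j$ lies within $(1+o(1))\ell_j$ of $x$. Its outer wave, or one of its core waves, gives
$$\log m\ge g_j(t)-(2+o(1))N_j\ell_j. \tag{12}$$

Suppose first that $|\sigma-j|\ge1$. Apply (12) with the integer $j'$ nearest to $\sigma$. We have $g_{j'}(t)-g_j(t)\ge e^\sigma/(2j)$, whereas $N_{j'}\ell_{j'}=O(e^\sigma/j^2)$. This proves (11) in this case.

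If $|\sigma-j|\le1$, the following cases remain.

- For an outer wave with $\rho\ge3\ell_j$, compare (9) with (12).
- For an outer wave with $b_j/2\le\rho\le2b_j$, we have $m\ge e^\phi$ and
$$\phi-\log|V|\ge N_j\rho\Big(1-o(1)-\frac{\rho}{4b_j}\Big)\ge\frac{j^2}4.$$
- For a core wave, $|V|=e^\phi\le m$ in $Z^0$. Where $\rho\ge12b_j$ we have $\phi\le g_j(t)-3N_j\rho$, so the outer wave of the same cylinder is larger, and its cutoff is $1$.

This proves (11). Since $|\zeta|\le CN_j$, it also shows that $m$ varies by a bounded factor over distances $O(1/N_j)$.

*Step 4: an approximate solution.* Summing over all waves, put
$$u^0=\operatorname{Re}\sum N_j^{-1}\nu(y)\cdot\nabla(\chi V),\qquad F=\operatorname{Re}\sum N_j^{-1}\nu(y)\,\Delta(\chi V).$$
Then $\Delta u^0=\nabla\cdot F$. Let $N(x)=\sigma^2e^\sigma$. By (8), (10) and (11), for large $\sigma$,
$$|\partial^\alpha u^0|\le C_\alpha N^{|\alpha|}m,\qquad|\partial^\alpha F|\le C_\alpha N^{1+|\alpha|}m\,\varepsilon, \tag{13}$$
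where
$$\varepsilon(x)=\sum_{Z\ni x}j^{-1}(1+\rho/b_j)^{-4n}.$$

The functions $u^0(x+\cdot/N(x))/m(x)$ satisfy (3) uniformly for large $\sigma(x)$. Otherwise there would be points $x_k$, with $\sigma(x_k)\to\infty$, for which all derivatives of positive order of these functions tend to zero at the origin. A subsequence converges in $C^\infty_{\rm loc}$ to a finite sum $\operatorname{Re}\sum A_ie^{\zeta_i\cdot x}$.

A wave attaining the maximum in $m(x_k)$ contributes a nonzero coefficient. By (S), the exponents $\zeta_i,\overline{\zeta_i}$ with $A_i\ne0$ are distinct and nonzero. Hence the limit is analytic and nonconstant, a contradiction.

*Step 5: correction.* Cover $\{-\delta\le t<0\}$ by balls $B(x_i,r_i)$, $r_i=1/N(x_i)$, whose triples have bounded overlap. Split $-F$ by a partition of unity at the same scale. For small $\delta$ the Remark applies to $(1,u^0)$, with $m_i=m(x_i)$ and $\varepsilon_i=\sup_{B(x_i,r_i)}\varepsilon$. It gives a smooth solution
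$$\gamma^\sharp=1+\sum a_i,\qquad u^\sharp=u^0+\sum v_i$$
of finite type in $\{-\delta<t<0\}$.

Since $\varepsilon\le C/\sigma$, we have $\gamma^\sharp\to1$ at $\partial O$. Since $m\le\exp(-e^\sigma)$, all derivatives of $u^\sharp$ tend to zero there. Extending by $1$ and $0$ preserves the equation and proves (a) and (b). Finally,
$$\sum_i\|a_i\|_{W^{s,1}}\le C\sum_i\varepsilon_i^{1/4}r_i^{n-s}\le C\sum_j\#\Gamma_j\,N_j^s\int_{\mathbb R^{n-1}}\Big(1+\frac{|x'|}{b_j}\Big)^{-n}dx'.$$
This is at most $C\sum_jj^Ce^{j(s-n+1)}$, which is finite for $s<n-1$. $\square$

We next use this solution to confine the field of two opposite sources. It is essential that the bounds do not depend on the medium near the sources.

**Proposition 2.** *Let $Q_1,Q_2\subset O$ be disjoint closed boxes. There is an equicontinuous family $\mathcal G$ of conductivities on $\mathbb R^n$, with common positive upper and lower bounds, having the following properties.*

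(a) *Its members are smooth off $\partial O$ and equal $1$ outside $O$ and near $Q_1\cup Q_2$. The set $\mathcal G-1$ is bounded in $W^{s,1}$ for each $0<s<n-1$.*

(b) *Let $\gamma_{\rm in}$ be any uniformly elliptic conductivity equal to $1$ outside $Q_1\cup Q_2$, and let $f_i$ be bounded probability densities supported in $Q_i$. Then there is $\gamma_{\rm out}\in\mathcal G$ such that, for $\gamma=\gamma_{\rm in}\gamma_{\rm out}$, every solution of $L_\gamma u=0$ near $\overline O$ satisfies*
$$\int f_1u\,dx=\int f_2u\,dx.$$

**Proof.** It suffices to find $\gamma_{\rm out}$ and $\tilde v\in H^1(\mathbb R^n)$, supported in $\overline O$, with $-L_\gamma\tilde v=f_1-f_2$. Indeed, then $\int(f_1-f_2)u=\int\gamma\nabla\tilde v\cdot\nabla u=0$.

Decrease $\delta$ so that $Q_1\cup Q_2\subset\{t<-\delta\}$. Take four adjacent collars $A_0,A_1,X,A_2$, listed outward, with closures in $\{-\delta<t<0\}$. Let $S$ and $S'$ be the inner and outer boundaries of $X$, and let $O'$ be the domain enclosed by $S$.

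*Step 1: a compact set of inner fields.* Solve
$$-L_{\gamma_{\rm in}}v_i=f_i\ \text{ in }O',\qquad\partial_\nu v_i+v_i=0\ \text{ on }S.$$
Then $v_i\ge0$, $\int_Sv_i=1$, and $v_i$ is harmonic in the connected set $U=O'\setminus(Q_1\cup Q_2)$.

Compare $v_i$ with the harmonic function which equals $1$ on the inner boundary of $A_0$ and satisfies the Robin condition on $S$. This bounds the minimum of $v_i$ on that inner boundary. Harnack's inequality and boundary regularity then bound all derivatives of $v_i$ on compact subsets of $U\cup S$, independently of $\gamma_{\rm in}$ and $f_i$.

Thus the functions $v=v_1-v_2$ have compact closure $\mathcal K$ in $C^\infty(U\cup S)$. Every $v_*\in\mathcal K$ is harmonic, satisfies the Robin condition, and has $\int_Sv_*=0$. Its flux around $Q_1$ is nonzero. Hence it has finite type, and $v_*|_S\not\equiv0$.

*Step 2: matching the currents.* Fix $v_*\in\mathcal K$. Put $(\gamma_0,u_0)=(1,v_*)$ on $A_1$ and $(\gamma_0,u_0)=(\gamma^\sharp,\epsilon u^\sharp)$ on $A_2$. Let $\mathbf n$ be the unit normal on $\partial X$ pointing into $X$, and set
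$$f=u_0|_{\partial X},\qquad g=-\gamma_0\partial_{\mathbf n}u_0.$$
Then $g=f$ on $S$, and $g$ has integral zero on each of $S$ and $S'$.

Choose $c>0$ such that $S\cap\{f>c\}$ and $S\cap\{f<-c\}$ are nonempty. Put $c_\pm=\pm c$ and $c_0=0$. For a fixed small $\epsilon>0$ we can partition $\{g\ne0\}$ into measurable sets $P_+,P_-,P_0$ with
$$\int_{P_i}g=0,\qquad(f-c_i)g>0\ \text{ on }P_i.$$
Namely, $P_\pm$ consists of $S'\cap\{\pm g<0\}$ and a subset of $S\cap\{\pm f>c\}$ carrying the opposite total current. The remaining set $P_0$ lies in $S$.

Restrict $g$ to large compact subsets of the six sets $P_i\cap\{\pm g>0\}$, mollify, and restore the six integrals by positive factors. This gives smooth functions $g_i$ with disjoint supports and integral zero, such that
$$k=\sum_i\frac{g_i}{f-c_i}$$
is smooth and nonnegative. The sum $g'=\sum g_i$ has integral zero on each of $S,S'$, and is as close to $g$ in $L^2$ as we wish.

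*Step 3: a medium carrying these currents.* We use thin, highly conducting connections; compare [CS]. Choose connected open sets $E_i\subset X$ with disjoint closures, such that $E_i$ contains a one-sided neighborhood of $\operatorname{supp}g_i$. They are obtained by joining finitely many thin neighborhoods by tubes around disjoint arcs, which is possible as $n\ge3$.

There is a smooth divergence-free field $J$ on $\overline X$, vanishing in $X\setminus\bigcup E_i$, with $J=g'\mathbf n$ on $\partial X$. To find it, extend $g_i\mathbf n$ without divergence along the normals and cut it off. The resulting divergence has integral zero and can be removed inside $E_i$.

Choose $u^\flat\in C^\infty(\overline X)$ equal to $c_i$ on $E_i$. Let $r=\operatorname{dist}(x,\partial X)$, and extend $k$ and $f^\flat=f-u^\flat|_{\partial X}$ constantly along the normals. For small $h>0$ define, in $X$,
$$u_h=u^\flat+f^\flat(1-r/h)_+,\qquad
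\gamma_h=\begin{cases}hk+h^2,& r<h,\\ h^{-1},& r\ge h,\ x\in\bigcup E_i,\\ h,&\text{otherwise.}\end{cases}$$
In the layer $r<h$, both $J$ and $-\gamma_h\nabla u_h$ equal $g'\mathbf n+O(h)$. Outside the layer, $\nabla u_h=0$ in $\bigcup E_i$ and $J=0$ elsewhere. Hence
$$\int_X\gamma_h^{-1}|J+\gamma_h\nabla u_h|^2dx=O(h). \tag{14}$$
Extend $\gamma_h,u_h$ by $\gamma_0,u_0$ to $D=A_1\cup\overline X\cup A_2$. By dominated convergence, we can change $\gamma_h$ inside $X$ so that it becomes smooth and positive on $\overline D$ and (14) still holds.

For $\psi\in H^1(D)$ put
$$\mathcal R(\psi)=\int_X(J+\gamma_h\nabla u_h)\cdot\nabla\psi+\int_{\partial X}(g'-g)\psi.$$
If $\psi\in H_0^1(D)$, this equals $\int_D\gamma_h\nabla u_h\cdot\nabla\psi$. By (14) and the trace and Poincaré inequalities on $A_1$ and $A_2$,
$$|\mathcal R(\psi)|\le\eta\,\|\gamma_h^{1/2}\nabla\psi\|_{L^2(D)}.$$
Here $\eta$ is arbitrarily small if we choose first $g'$ and then $h$.

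Let $z\in H^1(D)$ solve $\int_D\gamma_h\nabla z\cdot\nabla\psi=-\mathcal R(\psi)$ for all $\psi\in H^1(D)$. Then $L_{\gamma_h}(u_h+z)=0$ in $D$. On each of $A_1,A_2$, the function $z$ is a solution with zero total flux and energy at most $\eta^2$. It is therefore close to a constant in $C^\infty$ on smaller collars. We normalize the constant on $A_2$ to be zero.

Apply Lemma 2 in these two smaller collars. We obtain a conductivity and a solution which equal $(1,v_*+\mathrm{const})$ on $A_0$ and $(\gamma^\sharp,\epsilon u^\sharp)$ beyond $A_2$, and which are smooth in between.

*Step 4: uniformity.* If $v\in\mathcal K$ is close to $v_*$, Lemma 2 joins $v+\mathrm{const}$ to $v_*+\mathrm{const}$ across $A_0$. This produces $\gamma_{\rm out}$ and $\tilde v$. Finitely many such neighborhoods cover $\mathcal K$. Thus $\mathcal G$ consists of finitely many conductivities and their modifications in $A_0$, which are uniformly positive and bounded in $C^\infty$. $\square$

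We can now construct the conductivities of the main theorem.

**Proof of Theorem 3.** *Step 1: the Cantor set.* Let $Q$ be the closed box centered at $0$ with sides $2^{1/n},2^{2/n},\dots,2$. Halving its longest side gives two boxes similar to $Q$, with ratio $2^{-1/n}$. Fix
$$2^{-1/(n-2)}<\lambda<2^{-1/n}.$$
There are similarities $T_1,T_2$ of ratio $\lambda$ such that the boxes $Q_i=T_iQ$ are disjoint and lie in the interior of $Q$. Choose a smooth convex $O$ with $Q_1\cup Q_2\subset O\subset Q$. After a dilation and translation of $\Omega$, we may assume $\overline O\subset B$.

Define $r_k$ by
$$2^kr_k^{n-2}=(1+k/k_0)^2,$$
with $k_0$ so large that $\theta_k=r_{k+1}/(\lambda r_k)\le1$. For words $\omega$ of length $k$ in $\{1,2\}$, set $S_\emptyset=\mathrm{Id}$ and $S_{\omega i}(x)=S_\omega T_i(\theta_kx)$. The similarity $S_\omega$ has ratio $r_k$. The cells $O_\omega=S_\omega O$ of each generation are disjoint, and $\overline O_{\omega i}\subset S_\omega Q_i$. Put
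$$K=\bigcap_k\bigcup_{|\omega|=k}\overline O_\omega.$$

Let $\mu$ be the probability measure on $K$ which gives mass $2^{-k}$ to each cell of generation $k$. A ball of radius $r_k$ meets a bounded number of these cells. Hence $K$ has dimension $n-2$, and
$$\sup_x\int|x-y|^{2-n}d\mu(y)\le C\sum_k(2^kr_k^{n-2})^{-1}<\infty. \tag{15}$$

*Step 2: the conductivity.* Fix $L\ge1$ and start with conductivity $1$. Treat the cells of generations $L-1,L-2,\dots,0$ in this order. In each cell apply Proposition 2, rescaled, taking for $f_i$ the uniform density on one cell of generation $L$ inside the $i$-th child. We obtain
$$\gamma^L=1+\sum_{|\omega|<L}(\gamma_\omega^L-1)\circ S_\omega^{-1},\qquad\gamma_\omega^L\in\mathcal G.$$
The summands have disjoint supports, so the ellipticity bounds are those of $\mathcal G$. By induction, every solution of $L_{\gamma^L}u=0$ near $\overline O$ has the same average over all cells of generation $L$. For $0<s<2\le n-1$,
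$$\|\gamma^L-1\|_{W^{s,1}}\le C_s\sum_k2^kr_k^{n-s}=C_s\sum_k(1+k/k_0)^2r_k^{2-s}<\infty. \tag{16}$$
By equicontinuity, a subsequence of $\gamma^L$ converges locally uniformly off $K$. Its limit $\gamma$ satisfies (i) and the bound (16).

Let $L_\gamma u=0$ near $\overline O$. On a slightly larger smooth domain, let $u_L$ solve $L_{\gamma^L}u_L=0$ with the boundary values of $u$. By the energy estimate and dominated convergence, $u_L\to u$ in $H^1$. By the De Giorgi–Nash estimate, the $u_L$ are equicontinuous on $\overline O$ and converge uniformly there. Since the cells shrink to points,
$$u\ \text{ is constant on }K. \tag{17}$$

*Step 3: the space $\mathcal W$.* This step and the next follow the idea of [O]. Let $\varphi\in L^\infty(\mu)$ have integral zero. By (15), $\varphi\mu\in H^{-1}(\Omega)$. Let $w\in H^1_0(\Omega)$ solve
$$-L_\gamma w=\varphi\mu.$$
These functions form an infinite-dimensional space $\mathcal W$. They are continuous off $K$. They are bounded by (15), since the Green function of a uniformly elliptic operator satisfies $0\le G(x,y)\le C|x-y|^{2-n}$ [GW].

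Given $\psi\in C_c^\infty(\Omega\setminus\overline O)$, solve $-L_\gamma u=\psi$ in $H_0^1(\Omega)$. Then (17) gives $\int w\psi=\int u\varphi\,d\mu=0$. Thus $w=0$ outside $\overline O$, which proves (i) for $\gamma_w$.

*Step 4: the measurements.* Let $u$ solve (1), and let $c$ be its value on $K$. Put
$$h=1+w,\qquad\tilde u=c+\frac{u-c}{h}.$$
Since $u$ is bounded on $\overline O$, we have $\tilde u\in H^1(\Omega)$, and $\gamma_w\nabla\tilde u=\gamma(h\nabla u-(u-c)\nabla w)$. For $\psi\in C_c^\infty(\Omega)$,
$$\int\gamma_w\nabla\tilde u\cdot\nabla\psi=\int\gamma\nabla u\cdot\nabla(h\psi)-\int\gamma\nabla w\cdot\nabla\big((u-c)\psi\big)=-\int(u-c)\psi\varphi\,d\mu=0.$$
So $L_{\gamma_w}\tilde u=0$. Outside $\overline O$ we have $\tilde u=u$ and $\gamma_w=\gamma$. This proves (iii).

*Step 5: regularity.* By (16) and (2), $\gamma-1\in H^{1-\epsilon}(\mathbb R^n)$ for $0<\epsilon<1$. If $\gamma_R$ is the mollification of $\gamma$ at scale $1/R\le1$, then
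$$\|\nabla\gamma_R\|_{L^2}+R\|\gamma-\gamma_R\|_{L^2}\le C_\epsilon R^\epsilon.$$
Extend $w$ by zero and write
$$\Delta w=-\frac{\varphi\mu}{\gamma_R}+\gamma\nabla w\cdot\nabla\frac1{\gamma_R}+\nabla\cdot\Big(\Big(1-\frac\gamma{\gamma_R}\Big)\nabla w\Big).$$
Since $\nabla w\in L^2$, the Littlewood–Paley piece of $\Delta w$ at frequency $R$ has $L^1$ norm $O(R^\epsilon)$. That of $w$ therefore has $L^1$ norm $O(R^{\epsilon-2})$. Thus $w\in W^{s,1}$ for all $s<2$.

As $W^{s,1}\cap L^\infty$ is an algebra, the same holds for $\gamma_w-1$. Now (ii) follows from (2). $\square$

Proposition 2 also gives a second kind of counterexample. Here the conductivity is unbounded at one point, and no Cantor set is needed.

**Theorem 4.** *Let $\Omega\subset\mathbb R^n$, $n\ge3$, be a bounded smooth domain. There are distinct conductivities $\gamma_1,\gamma_2$, bounded below by a positive constant and each continuous except at one point, such that $\log\gamma_i\in W^{1,p}(\Omega)$ for all $1\le p<n-1$ and*
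$$Q_{\gamma_1}(f)=Q_{\gamma_2}(f)<\infty\quad\text{for all }f\in H^{1/2}(\partial\Omega).$$

**Proof.** Assume $\overline O\subset\Omega$. Apply Proposition 2 with $\gamma_{\rm in}=1$ and with $f_i$ uniform on a small ball in $Q_i$ centered at $x_i$. Let $\gamma$ be the resulting conductivity. By the mean value property, every solution near $\overline O$ satisfies $u(x_1)=u(x_2)$. By symmetry, the Dirichlet Green functions $G_i=G(\cdot,x_i)$ then agree outside $\overline O$. Put
$$h_i=1+G_i,\qquad\gamma_i=h_i^2\gamma.$$
These conductivities blow up at different points. Near $x_i$ we have $|\nabla\log h_i|\le C/|x-x_i|$. Away from $x_i$, we have $\nabla h_i\in L^q$ for all $q<\infty$, because $\gamma$ is continuous. Together with (2), this gives the stated regularity.

Let $u$ solve (1), and put $c=u(x_1)=u(x_2)$ and $u_i=c+(u-c)/h_i$. The current
$$J_i=\gamma_i\nabla u_i=\gamma\big(h_i\nabla u-(u-c)\nabla h_i\big)$$
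is divergence free off $x_i$ and is $O(|x-x_i|^{2-n})$ near $x_i$. In particular, $u_i$ has finite energy.

If $\psi\in H^1_0(\Omega)$ has finite $\gamma_i$-energy, then $\int J_i\cdot\nabla\psi=0$. Indeed, by truncation we may take $\psi$ bounded, and cutting it off at distance $r$ from $x_i$ then produces an error tending to zero with $r$. Every competitor of finite energy lies in $H^1$, so $u_i$ is a minimizer. Moreover,
$$Q_{\gamma_i}(f)=\int J_i\cdot\nabla\tilde f\,dx$$
for any $H^1$ extension $\tilde f$ of $f$ vanishing near $\overline O$. Since $J_1=J_2$ outside $\overline O$, the energies agree. $\square$

For $n\ge4$, it follows that the hypothesis of Theorem 1(a) cannot be weakened to $\log\gamma_i\in W^{1,2}$ and a positive lower bound. We have not settled the remaining range $n-1\le p<n$ of the conjecture in [CJLT2]. Nor does Theorem 3 address the spaces with $s<1$ and $sp\ge2$.
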